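# Entire solutions and sharp front asymptotics for KPP systems in periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all entire solutions of cooperative KPP systems with space–time periodic coefficients, in every dimension. They correspond bijectively to finite measures on a compact set of exponents. This extends the Hamel–Nadirashvili conjecture, recently proved for the homogeneous concave equation, to periodic media, systems and non-concave reactions. We deduce that solutions with compactly supported data converge to critical pulsating fronts, with the logarithmic delay and a convergent shift.

## 1. Introduction

### Previous results

Consider first $u_t=\Delta u+f(u)$ with $f$ concave and $C^2$. Hamel and Nadirashvili [HN] built entire solutions by mixing travelling fronts. They conjectured that every entire solution with values in $[0,1]$ is a limit of such mixtures. Guo, Wang and Zhou [GWZ] proved this in October 2026, together with a measure representation of the critical solutions. Their proof uses concavity and Li–Yau estimates for the homogeneous equation. Hamel and Rossi [HR] had conjectured that every one-dimensional transition front has asymptotic past and future speeds and profiles, and that a front with critical mean speed is a travelling wave.

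In periodic media, pulsating fronts exist [BH, N]. For time-independent coefficients they are unique among pulsating fronts of the same speed and direction [HRq, DLX]. In dimension one, an entire solution trapped between two shifts of the critical front is itself such a shift [HNRR]. To my knowledge, no classification of all entire solutions is known in periodic media, or for non-concave $f$.

For compactly supported data in a homogeneous medium, sharp asymptotics are due to Bramson [B] and, in $\mathbb R^N$, to Roquejoffre, Rossi and Roussier-Michon [RRR]. In one-dimensional periodic media, [HNRR] proves convergence up to a bounded time-dependent shift, and [LTZ] obtains sharp results for branching Brownian motion. For $N\ge2$, Shabani [S] locates the front of $u_t=\Delta u+r(x)f(u)$ up to $O(1)$.

### Setting

We study

$$\partial_tu_i=\mathcal L_iu_i+F_i(t,x,u),\qquad x\in\mathbb R^N,\quad 1\le i\le \ell,\quad u\in[0,1]^\ell. \tag{1}$$

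Each $\mathcal L_i$ is a uniformly elliptic second-order operator in nondivergence form, with no zeroth-order term. Its coefficients, $F$ and $D_uF$ are Hölder continuous and $\mathbb Z^{1+N}$-periodic in $(t,x)$. Put $R=D_uF(t,x,0)$.

For $\lambda\in\mathbb R^N$, the system linearized at $0$ has a solution $e^{k(\lambda)t+\lambda\cdot x}\varphi_\lambda(t,x)$ with $\varphi_\lambda$ positive and periodic. This determines $k(\lambda)$. We assume:

**(A)** $F(t,x,0)=F(t,x,\mathbf 1)=0$ and $k(0)>0$. For $i\ne j$, $\partial_{u_j}F_i\ge0$ and $R_{ij}>0$. The only entire solution with positive infimum is $\mathbf 1$.

The last condition holds if $F_i(t,x,s\mathbf 1)>0$ for $0<s<1$. We also assume one of two KPP conditions.

**(B1)** $D_uF(t,x,u)\le R(t,x)$ entrywise.

**(B2)** Equation (1) is $u_t=\operatorname{div}(a(x)\nabla u)+F(x,u)$ with $a$ symmetric. Moreover $0<F\le Ru$ for $0<u<1$, and $F_u\le R$ for $u$ near $0$.

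We treat the index $i$ as part of the space variable, so $\int dy$ includes a sum over components. Let $o$ be the point $t=0$, $x=0$, $i=1$, and normalize $\varphi_\lambda(o)=1$. Let $\Gamma(t,x;s,y)$ be the fundamental solution of the linearized system, and put $p_T(y)=\Gamma(o;-T,y)$.

By Lemma 4 below, $\lambda\mapsto\zeta=\nabla k(\lambda)$ is a diffeomorphism of $\mathbb R^N$. With $k^*$ the Legendre transform, set

$$\sigma(\zeta)=-k^*(\zeta)=k(\lambda)-\lambda\cdot\nabla k(\lambda),\qquad W=\{\sigma\ge0\},\qquad K=(\nabla k)^{-1}(W). \tag{2}$$

The function $\sigma$ is concave, with $\nabla\sigma=-\lambda$ and maximum $k(0)$. So $W$ is a smooth convex body. Since $\sigma$ decreases strictly along rays in $\lambda$, the set $K$ is star-shaped. We identify measures on $W$ and on $K$ through $\nabla k$.

### New results

Let $\mathcal E$ be the set of entire solutions other than $\mathbf 1$, with locally uniform convergence.

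**Theorem 1.** For $u\in\mathcal E$, the measures $\mu_T$ defined by

$$\langle\mu_T,\chi\rangle=\int p_T(y)\,u(-T,y)\,\sigma_+(y/T)\,\chi(y/T)\,dy$$

converge weakly as $T\to\infty$. Call the limit the *trace* of $u$.

1. The trace is a homeomorphism from $\mathcal E$ onto the finite nonnegative measures on $K$. Write $u_\mu$ for the solution with trace $\mu$.
2. $u_\mu\le u_{\mu'}$ if and only if $\mu\le\mu'$.
3. If translation by $(t_0,x_0)$ preserves (1), then $u_\mu(\cdot+t_0,\cdot+x_0)$ has trace $e^{k(\lambda)t_0+\lambda\cdot x_0}\mu$.
4. Let $V_\mu(t,x)=\int e^{k(\lambda)t+\lambda\cdot x}\mu(d\lambda)$. Along any sequence of triples $(\mu,t,x)$, we have $u_\mu\to0$ iff $V_\mu\to0$, and $u_\mu\to\mathbf 1$ iff $V_\mu\to\infty$.

It follows that

$$u_{a\delta_\lambda}(t,x)=\Phi_\lambda\big(k(\lambda)t+\lambda\cdot x+\log a,\ t,\ x\big).$$

Here $\Phi_\lambda(\xi,t,x)$ is jointly continuous, is periodic in $(t,x)$, and increases in $\xi$ from $0$ to $\mathbf 1$, with uniform limits. For $\lambda=-se$ with $s>0$ and $|e|=1$, this is a pulsating front in direction $e$ with speed $c(s)=k(-se)/s$. Since $c'(s)=-\sigma/s^2$, the critical fronts are those with $\lambda\in\partial K$.

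A *transition front in direction $e$* is an entire solution that tends uniformly to $\mathbf 1$ and to $0$ as $x\cdot e-X(t)\to-\infty$ and $+\infty$ respectively, for some function $X$.

**Corollary 2.**

(a) Every entire solution is a limit of finite mixtures. A finite mixture is the least entire solution above finitely many pulsating fronts.

(b) The transition fronts in direction $e$ are exactly the $u_\mu$ with $\mu\neq0$ compactly supported in $\{-se:s>0\}$. Let $s_1\le s_2$ be the extremes of the support. Then $X(t)/t$ tends to $c(s_1)$ as $t\to+\infty$ and to $c(s_2)$ as $t\to-\infty$. In these limits the solution approaches shifts of the corresponding pulsating fronts, uniformly in $x$.

In particular, a transition front with a global mean speed, critical or not, is some $u_{a\delta_\lambda}$. This proves the conjectures of [HR] quoted above, in periodic media.

For the Cauchy problem, put $H(t,x)=t\sigma(-x/t)$. Let $\lambda(t,x)\in\partial K$ be the radial projection of $(\nabla k)^{-1}(-x/t)$, chosen arbitrarily when this vector is zero.

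**Theorem 3.** Let $u$ solve (1) with nonzero compactly supported data at $t=0$. There is $\beta\in C(\partial K)$ such that, with $\lambda=\lambda(t,x)$,

$$\lim_{t\to\infty}\ \sup_x\Big|u(t,x)-\Phi_\lambda\Big(H(t,x)-\frac{N+2}2\log t+\beta(\lambda),\,t,\,x\Big)\Big|=0 .$$

### Method

Vo and Trang [VT] construct critical fronts by differentiating the positive linear modes with respect to the exponent. They control the tangent defect $\partial_sb_s-b_s/s$ of the instantaneous growth rate $b_s(t)$. In a periodic medium the mean of this defect is $-\sigma/s$.

We use $\sigma$ at all exponents at once, as a weight against the fundamental solution. The nonlinearity matters only where this weight nearly vanishes, so the weighted mass is almost conserved. Theorem 3 also uses the adjoint of the differentiated mode. Both quantities are analogues of the derivative martingale of Lalley and Sellke [LS].

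We freely use the comparison principle, the strong maximum principle and parabolic compactness. Below, $T$ always exceeds a constant depending only on (1), and "dyadic" means a power of $2$.

## 2. Linear estimates

The kernel $\Gamma$ is continuous and positive. For $0<t-s\le2$ it is at most $C\gamma_{t-s}(x-y)$, where $\gamma_s(x)=s^{-N/2}e^{-c|x|^2/s}$ [F]. The next lemma follows the classical spectral proof of the local limit theorem.

**Lemma 4.** The function $k$ is analytic and superlinear, and $D^2k>0$. For $\lambda$ in a compact set and $\tau=t-s\ge1$,

$$\Gamma(t,x;s,y)\le C\tau^{-N/2}\exp\Big(\tau k(\lambda)-\lambda\cdot(y-x)-\frac{|y-x-\tau\nabla k(\lambda)|}{\sqrt\tau}\Big). \tag{3}$$

As $\tau\to\infty$, uniformly for bounded $\zeta=(y-x)/\tau=\nabla k(\lambda)$,

$$\Gamma(t,x;s,y)=(\kappa(\lambda)+o(1))\,\tau^{-N/2}e^{\tau\sigma(\zeta)}\varphi_\lambda(t,x)\psi_\lambda(s,y). \tag{4}$$

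Here $\kappa=\det(2\pi D^2k)^{-1/2}$, and $\psi_\lambda>0$ is the periodic adjoint eigenfunction, analytic in $\lambda$.

*Proof.* For $z=\lambda+i\theta$ with $\theta\in[-\pi,\pi]^N$, put

$$\Gamma_z(t,x;s,y)=\sum_{n\in\mathbb Z^N}\Gamma(t,x;s,y+n)e^{z\cdot(y+n-x)}.$$

These kernels are entire in $z$ and form an evolution on the torus. Fourier inversion gives

$$\Gamma\, e^{\lambda\cdot(y-x)}=(2\pi)^{-N}\int\Gamma_{\lambda+i\theta}\,e^{-i\theta\cdot(y-x)}d\theta .$$

For $\tau=1$ and $x,y$ in the unit cell, the terms $n=0,e_1,\dots,e_N$ are bounded below in modulus. Hence $|\Gamma_z|\le(1-c|\theta|^2)\Gamma_\lambda$. By composition, $|\Gamma_z|\le Ce^{\tau(k(\lambda)-c|\theta|^2)}$ for $\tau\geq1$.

The Krein–Rutman theorem and analytic perturbation of the period map give

$$\Gamma_z=e^{\tau k(z)}\varphi_z(t,x)\psi_z(s,y)+O(e^{\tau(k(\lambda)-c)})$$

for $z$ within a fixed distance $2\theta_0$ of $\lambda$, with all terms holomorphic. Thus $\operatorname{Re}k(\lambda+i\theta)\le k(\lambda)-c|\theta|^2$, so $D^2k>0$. Keeping a single term of the sum gives $e^{k(\lambda)}\ge c_ne^{\lambda\cdot n-\sqrt N|\lambda|}$ for every $n$, so $k$ is superlinear.

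For $|\theta|\le\theta_0$ we differentiate the expansion. For $|\theta|>\theta_0$ we use Cauchy's estimate with radius $1/\tau$. This yields

$$|\Gamma_z|+|\nabla_z\Gamma_z-\tau k'(z)\Gamma_z|\le Ce^{\tau(k(\lambda)-c|\theta|^2)}, \tag{5}$$

where $k'(z)$ means $\nabla k(z)$ in the first case and $0$ in the second.

Inversion now gives (3) without its last term. Applying that bound at $\lambda+h$, with a suitable $|h|=\tau^{-1/2}$, gives (3). Substituting $\theta=\theta'/\sqrt\tau$ and using dominated convergence gives (4). ∎

Fix $\rho$ so that the ball $B_\rho$ contains the $2$-neighbourhood of $W$ and $\int_{|y|>\rho T}p_T\le Ce^{-T}$. This is possible by (3) with $|\lambda|=1$. Then, for all real $h$,

$$\int_{\{T\sigma(y/T)\le h\}}p_T\le CT^Ne^h+Ce^{-T}. \tag{6}$$

For $S>T$, define a probability density in $x$ by

$$\pi_{S,T}(y,x)=p_T(x)\,\Gamma(-T,x;-S,y)/p_S(y).$$

These are the transition densities of a Markov process whose time index decreases.

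**Lemma 5.** Let $1\le\tau=S-T\le T$ and $\zeta=y/S\in B_\rho$. Then:

(a) $\pi_{S,T}(y,x)\le C\tau^{-N/2}e^{-|x-T\zeta|/\sqrt\tau}$. In particular, $\int|x/T-\zeta|^2\pi_{S,T}\,dx\le C\tau/T^2$.

(b) $\pi_{S,T}(y,x)\ge c\tau^{-N/2}$ if $\tau$ is large and $|x-T\zeta|\le3\sqrt\tau$.

(c) $\big|\int(x/T-\zeta)\pi_{S,T}\,dx\big|\le C/T$.

*Proof.* Let $\nabla k(\lambda)=\zeta$. For (a), use (3) in the numerator and (4) in the denominator. For (b), use (4) three times and expand $\sigma$ at $\zeta$; the linear terms cancel.

For (c), observe that $e^{\lambda\cdot y}p_S(y)\int(x/T-\zeta)\pi_{S,T}\,dx$ is the inverse Fourier transform of

$$\frac1T\int_{\rm cell}\nabla_z\Gamma_z(o;-T,x)\,\Gamma_z(-T,x;-S,y)\,dx-\frac1S\nabla_z\Gamma_z(o;-S,y).$$

By (5), each of the two terms equals $k'(z)\Gamma_z(o;-S,y)+O(T^{-1}e^{Sk(\lambda)-cT|\theta|^2})$. So the transform is $O(T^{-1-N/2}e^{Sk(\lambda)})$. Now use (4). ∎

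## 3. The weighted mass

Let $U$ be the linear evolution over one period. A *subsolution* is a sequence of functions $0\le w_T\le1$, indexed by an interval of integers, such that

$$g_T:=Uw_{T+1}-w_T\ge0 .$$

Note that $g_T\le C$. Let $m_T$ and $n_T$ be the images of $p_Tw_T\,dy$ and $p_Tg_T\,dy$ under $y\mapsto y/T$. Write $|\cdot|$ for total mass, and set

$$\mu_T=\sigma_+m_T,\qquad M(T)=|m_T|,\qquad I(T)=|\mu_T|.$$

Since $M(T+1)-M(T)=|n_T|$, the function $M$ is nondecreasing.

Both (B1) and (B2) give $0\le Ru-F(t,x,u)\le C|u|^{1+\alpha}$ for some $0<\alpha\le1/N$. Hence, for any solution $u$, the sequence $u_T=u(-T,\cdot)$ is a subsolution. It also satisfies

$$g_T(x)\le C\Big(\int e^{-c|x-z|^2}u_{T+1}(z)\,dz\Big)^{1+\alpha}. \tag{7}$$

Indeed, Duhamel's formula bounds $g_T$ by $C\int_0^1\gamma_{1-s}*(\gamma_s*u_{T+1})^{1+\alpha}ds$. Minkowski's inequality and $\gamma_s^{1+\alpha}\le s^{-1/2}\gamma_s$ then give (7).

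For any subsolution and $x/T\in W$,

$$\int e^{-c|x-z|^2}w_{T+1}(z)\,dz\le CT^{N/2}e^{-T\sigma(x/T)}\big(M(T+1)+1\big). \tag{8}$$

This holds because (4) gives $p_{T+1}(z)\ge cT^{-N/2}e^{T\sigma(x/T)-C|x-z|}$ for $|x-z|\le T$, while the remaining $z$ contribute $O(e^{-cT^2/2})$.

Write $\|\chi\|_j=\sup|\nabla^j\chi|$ and $\|\chi\|=\|\chi\|_0+\|\chi\|_1+\|\chi\|_2$.

**Lemma 6.** Let $w$ be a subsolution and $T\le S\le2T$. Put $\varepsilon=M(S)/T+T^{-8}$ and $\Lambda=\sum_{T\le s<S}\sigma_+n_s$. Then

$$|\langle\mu_S-\mu_T-\Lambda,\chi\rangle|\le C(\|\chi\|_0\log T+\|\chi\|_1)\,\varepsilon+C(\|\chi\|_1+\|\chi\|_2)\frac{I(S)+\varepsilon\log T}T. \tag{9}$$

If $w$ comes from a solution and $M(S)\le T^2$, then

$$|\Lambda|\le C\varepsilon\log T. \tag{10}$$

For every subsolution, $0<\eta\le1$ and $T\ge T(\eta)$,

$$M(T)\le\frac{\sqrt T}\eta\,\mu_T\big(\{\sigma\ge\eta/\sqrt T\}\big)+C_1\eta M(2T)+CT^{-10}. \tag{11}$$

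The constants $C$ and $C_1$ depend only on (1).

*Proof.* Let $\tilde\sigma$ be smooth, equal to $\sigma$ near $W$, negative outside $W$, and constant near infinity. Multiply

$$w_T=U^{S-T}w_S-\sum_{T\le s<S}U^{s-T}g_s$$

by $p_T(x)(\tilde\sigma\chi)(x/T)$ and integrate. In each term on the right, $\tilde\sigma\chi$ is then averaged against $\pi_{s,T}$.

Write the increment of $\tilde\sigma\chi$ from $\zeta$ as $\chi(\zeta)\,\delta\tilde\sigma+\tilde\sigma(\zeta)\,\delta\chi+\delta\tilde\sigma\,\delta\chi$. By Lemma 5(a),(c) and Taylor's formula, averaging changes its value at $\zeta\in B_\rho$ by at most

$$\frac CT\Big(\|\chi\|_0+\|\chi\|_1+|\tilde\sigma(\zeta)|(\|\chi\|_1+\|\chi\|_2)\Big).$$

This error is integrated against $m_S+\sum n_s$, which has mass at most $2M(S)$. The contribution from outside $B_\rho$ is exponentially small.

By (6), each $m_s$ and $n_s$ gives mass $O(T^{-10})$ to $\{s\sigma\le-(N+10)\log s\}$. Therefore

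$$\Big\langle m_S+m_T+\sum n_s,\ \tilde\sigma_-\Big\rangle\le C\varepsilon\log T .$$

This proves (9) with $I(S)+|\Lambda|$ in place of $I(S)$. The case $\chi=1$ gives $|\Lambda|\le I(S)+C\varepsilon\log T$, and (9) follows.

For (10), estimates (3), (7) and (8) give $p_sg_s\le Cs^{N+4}e^{-\alpha s\sigma}$ where $\sigma\ge0$. So $n_s(\{s\sigma\ge C_0\log s\})\le Cs^{-10}$ for a large constant $C_0$. On the complement, $\sigma_+\le C\log T/T$.

For (11), the set $\{\sigma\ge\eta/\sqrt T\}$ gives the first term. By (6), the set $\{\sigma\le-\eta/\sqrt T\}$ gives the last. The remaining $x$ lie within $C\eta\sqrt T$ of $T\partial W$. This layer meets each ball of radius $\sqrt T$ in volume at most $C\eta T^{N/2}$. By Lemma 5(a), its $\pi_{2T,T}$-probability is at most $C_1\eta$. Finally use $w_T\le U^Tw_{2T}$. ∎

**Proposition 7.** For each $A\ge1$ there is $T_A$ with the following property. Let $u$ solve (1) for $t\ge-S$, with $S$ an integer. Suppose that

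$$I(S)\le A,\qquad b:=M(S)\,\frac{\log S}S\le1 .$$

Then for dyadic $T\in[T_A,S]$, with $C$ independent of $A$,

$$M(T)\le CA\sqrt T+CbT,\qquad|\langle\mu_S-\mu_T,\chi\rangle|\le C\|\chi\|\Big(\frac{A\log T}{\sqrt T}+b\Big). \tag{12}$$

*Proof.* Let $2^J$ be the largest dyadic number not exceeding $S$. By (9) and (10), replacing $S$ by $2^J$ changes $\langle\mu_S,\chi\rangle$ by at most $C\|\chi\|(b+A/S)$.

Put $a_j=2^{-j/2}M(2^j)$ and $I_j=I(2^j)$. Then $I_J\le CA$ and $J2^{-J/2}a_J\le Cb$. Fix $\eta$ with $\sqrt2C_1\eta\le1/4$. For $j_0\le j<J$, with $j_0$ a large constant, (11) and (9) give

$$a_j\le CI_j+\tfrac14a_{j+1}+1,\qquad I_j\le I_{j+1}+Cj2^{-j/2}(a_{j+1}+1).$$

Let $I^*=\max_{j_0\le j\le J}I_j$. The first inequality gives $a_j\le C(I^*+1)+4^{j-J}a_J$. Hence

$$\sum_{j\le i<J}i2^{-i/2}(a_{i+1}+1)\le Cj2^{-j/2}(I^*+1)+Cb .$$

If $j_0$ is large enough, the second inequality now yields $I^*\le CA$. This proves the bound on $M$.

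In particular, $M(2T)\le T^2$ for dyadic $T\in[T_A,2^{J-1}]$, so (10) applies. Summing (9) and (10) over dyadic scales proves the second bound. ∎

**Proposition 8.** There is $T_*$ such that every entire solution with $M(T_*)<1/(2k(0))$ satisfies $M(T)=O(\sqrt T)$ and $\limsup I(T)\le1$ along dyadic $T$.

*Proof.* Take $A=1$ in Proposition 7. Choose a dyadic $T_*\ge T_1$ and $h\ge1$ with $C(\log T_*/\sqrt{T_*}+1/h)\le1/2$. We claim that, for dyadic $S\geq T_*$,

$$\mu_S(\{S\sigma\ge h\log S\})<1 .$$

If not, restrict $u_S$ to this set and multiply it by a constant at most $1$, to obtain data with $I(S)=1$ and $b\le1/h$. By (12), the resulting solution has $I(T_*)\ge1/2$, hence $M(T_*)\ge1/(2k(0))$. It lies below $u$, which is a contradiction.

The claim and (6) give $M(S)\le CS^{N+h}$. For small $\eta$ and large dyadic $T$, the claim and (11) give

$$M(T)\le C\sqrt T+2^{-N-h-1}M(2T).$$

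Iterating gives $M(T)=O(\sqrt T)$. Finally, $I(T)\le1+hM(T)\log T/T$. ∎

## 4. Traces

Call a subsolution *tame* if it is defined for all large $T$, with $M(T)=O(\sqrt T)$ and $I(T)=O(1)$. By (9) and the monotonicity of $M$, it suffices to check this at dyadic times.

For a tame subsolution, summing (9) with $\chi=1$ shows that $\sum_s|\sigma_+n_s|<\infty$. Summing (9) again shows that $\mu_T$ converges weakly to a trace $\mu$. It also gives, uniformly in $\chi$ as $S\to\infty$,

$$|\langle\mu-\mu_S,\chi\rangle|\le o(1)\|\chi\|_0+C\frac{\|\chi\|_1}{\sqrt S}+C\frac{\|\chi\|_2}S. \tag{13}$$

Here $C$ depends on the subsolution. The trace and (13) extend by linearity to linear combinations of tame subsolutions.

**Lemma 9.** A tame subsolution with zero trace vanishes.

*Proof.* Suppose $M(T)=O(T^\gamma)$ with $0\le\gamma\le1/2$. Summing (9) from $T$ to infinity gives $I(T)=O(T^{\gamma-1}\log T)$. By (11),

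$$M(T)\le CT^{\gamma-1/3}+M(2T)/4,$$

so $M(T)=O(T^{\gamma-1/3})$. Applying this twice, starting from $\gamma=1/2$, gives $M(T)\to0$. Since $M$ is nondecreasing, $M\equiv0$. ∎

**Proposition 10.**

(a) Every $u\in\mathcal E$ is tame. Its measures $\mu_T$ converge along real $T$, and its trace transforms as in Theorem 1(3).

(b) Let $u^n$ solve (1) for $t\ge-S_n$, with $S_n\to\infty$. Suppose $\mu^n_{S_n}\to\mu$ and $M^n(S_n)\log S_n/S_n\to0$. Then every limit point of $(u^n)$ lies in $\mathcal E$ and has trace $\mu$. The same conclusion holds if $u^n\in\mathcal E$ and their traces converge to $\mu$.

(c) The trace is continuous on $\mathcal E$, and every finite nonnegative measure on $K$ is a trace.

(d) Theorem 1(4) holds for all solutions in $\mathcal E$ and their traces.

*Proof.* (a) Suppose first that $u$ is tame. For real $T+1\le S\le T+2$ and bounded Lipschitz $\chi\ge0$, comparison with the linear equation and Lemma 5(a) give

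$$\langle\mu_T,\chi\rangle\le\langle\mu_S,\chi\rangle+O(T^{-1/2}).$$

Squeezing between integer times gives convergence along real $T$.

If translation by $(t_0,x_0)$ preserves (1), it preserves $\varphi_\lambda$. Then (4) gives, uniformly for bounded $y/T=\nabla k(\lambda)$,

$$p_{T+t_0}(y-x_0)=\Gamma(t_0,x_0;-T,y)=\big(e^{k(\lambda)t_0+\lambda\cdot x_0}+o(1)\big)p_T(y).$$

Replacing $y/T$ by $(y-x_0)/(T+t_0)$ in $\sigma_+\chi$ costs $O(M(T)/T)$. So the translate is tame and has the stated trace.

Now let $u\in\mathcal E$. By (A), $\inf u=0$. Hence some lattice translates of $u$ converge to an entire solution with a zero in one component. This limit vanishes identically, by the strong maximum principle and $R_{ij}>0$. So some translate satisfies the hypothesis of Proposition 8. That translate is tame, and therefore so is $u$.

(b) Pass to the limit in (12) at fixed $T$. The limit solution has $M(T)=O(\sqrt T)$ and trace $\mu$. It is not $\mathbf 1$, for which $M(T)\ge ce^{k(0)T}$. The second assertion follows from the first by choosing $S_n$ large enough.

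(c) Let $u^n\to u$ in $\mathcal E$. After one lattice translation, Proposition 8 applies to $u$, and hence to $u^n$ for large $n$. The traces are therefore bounded, and (b) identifies their limit.

Next let $\mu=\sum a_j\delta_{\zeta_j}$ be a finite sum with $\sigma(\zeta_j)>0$. At time $-S$ take the data

$$\sum_j\frac{a_j\,1_{\{|y-S\zeta_j|<1\}}}{\ell\,|B_1|\,\sigma(y/S)\,p_S(y)} .$$

By (4), these data are exponentially small. Also $\mu_S\to\mu$ and $M(S)=O(1)$. So $\mu$ is a trace, by (b). Such measures are dense, and (b) then gives all measures.

(d) By (a), we may assume $(t,x)$ lies in the unit cell, where $V_\mu\asymp|\mu|$. If $|\mu|\to0$, all limit solutions vanish, by (b) and Lemma 9. If $|\mu|\to\infty$, they all equal $\mathbf 1$, by (c). If $|\mu|$ has a limit in $(0,\infty)$, they lie in $\mathcal E\setminus\{0\}$, by (b). Such solutions never take the values $0$ or $\mathbf 1$. ∎

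## 5. The trace determines the solution

**Proposition 11.** Let $u,u'\in\mathcal E$ have traces $\mu\le\mu'$. Suppose that

$$F_i(t,x,u)-F_i(t,x,u')\le\sum_jR_{ij}(u_j-u_j')_+\quad\text{wherever }u_i>u_i'. \tag{14}$$

Then $u\le u'$.

*Proof.* By (14) and the maximum principle, $w=(u-u')_+$ is a subsolution. It is tame because $w\le u$. Let $\nu$ be its trace. The function $w'=(u'-u)_+=w-u+u'$ satisfies (13), with trace $\nu'=\nu-\mu+\mu'\ge\nu$.

By Lemma 9, it suffices to prove $\nu=0$. Suppose $\nu\ne0$. We will show that diffusion then forces $w$ and $w'$ to overlap, although $\min(w,w')=0$.

**Step 1: a killed linear evolution.** Let $S$ be large and $S/2\le T\le S$. Put $D_s=\{x:\sigma(x/s)\ge S^{-3/4}\}$ and

$$P_T=(1_{D_T}U)(1_{D_{T+1}}U)\cdots(1_{D_{S-1}}U).$$

We claim that, for every tame $v$ and uniformly in $T$,

$$\int p_T\,\sigma_+(x/T)\,|P_Tv_S-v_T|\,dx\to0\qquad(S\to\infty).$$

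Define $\hat v_S=v_S$ and $\hat v_s=\min(1,U\hat v_{s+1})$. This is a subsolution above $v$. Put $\tilde v_s=P_sv_S$. By (8) and downward induction, $U\tilde v_{s+1}\le1$ on $D_s$. So $\tilde v$ is a subsolution below $\hat v$. Its losses $g_s$ vanish on $D_s$, so its measure $\Lambda$ has mass at most $S^{-3/4}M(S)=o(1)$.

By (9) with $\chi=1$, the weighted masses of $v_T$ and $\tilde v_T$ both equal $I(S)+o(1)$. That of $\hat v_T$ is at most $I(S)+o(1)$. Since $|\tilde v-v|\le(\hat v-\tilde v)+(\hat v-v)$, the claim follows.

By linearity the claim also holds for $w'$. Since $\min(w_T,w'_T)=0$, we obtain

$$\int p_T\,\sigma_+(x/T)\min(P_Tw_S,P_Tw_S')\,dx\to0. \tag{15}$$

**Step 2: nearby masses mix.** Let $X_S,X_{S-1},\dots$ be the Markov chain with transitions $\pi$, and put $\zeta_s=X_s/s$. Let $q_T(y,\cdot)$ be the density of $X_T$ when $X_S=y$ and the chain is killed on leaving the sets $D_s$. Then

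$$p_T\,P_Tf=\int p_S(y)f(y)\,q_T(y,\cdot)\,dy .$$

Fix $L\ge1$, and put $r=L/\sqrt S$ and $d=1/(L\sqrt S)$. We claim that there are $c_L>0$ and $T=T(S)\in[S/2,S]$ such that, for large $S$,

$$\int\sigma_+(x/T)\min\big(q_T(y,x),q_T(y',x)\big)dx\ge c_L\max\big(\sigma(\zeta),\sigma(\zeta')\big) \tag{16}$$

whenever $\zeta=y/S$ and $\zeta'=y'/S$ lie in $\{\sigma\ge d\}$ and $|\zeta-\zeta'|\le2\sqrt N r$.

For a small $\eta=\eta(L)$, set

$$\tau=\lfloor\eta S\rfloor,\qquad a=\sqrt\tau/S,\qquad n=\lceil2\sqrt Nr/a\rceil,\qquad T=S-n\tau .$$

Then $n$ is bounded in $S$, and $n\tau\le CL\sqrt\eta\, S\le S/2$. Let $z_j=\zeta+j(\zeta'-\zeta)/n$. By concavity, $\sigma(z_j)\ge d$. Choose $r_0=cd$ so that $\sigma$ varies by at most $d/2$ on each ball $B(z_j,2r_0)$. For small $\eta$ we have $a\le r_0$.

Suppose $|\zeta_s-z_j|\le a$ at time $s=S-j\tau$. By Lemma 5(b), the unkilled law of $X_{s-\tau}$ dominates $c_0$ times the uniform law on $\{x:|x/(s-\tau)-z_{j+1}|\le a\}$. Here $c_0>0$ does not depend on $\eta$.

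To be killed during these $\tau$ steps, $\zeta_t$ must move by more than $r_0$. We bound this probability by Ottaviani's argument. At the first such time $t$, we have $\zeta_t\in B_\rho$ except on an event of probability $o(1)$, by Lemma 5(a). From there, Chebyshev's inequality gives $|\zeta_{s-\tau}-\zeta_t|\le r_0/2$ with probability at least $1/2$. So the killing probability is at most

$$2\,\mathbb P(|\zeta_{s-\tau}-\zeta_s|\ge r_0/2)+o(1)\le CL^2\eta+o(1).$$

Choose $\eta$ so that this is at most $c_0/4$.

After $n-1$ blocks, the chain from $y$ is therefore alive and within $a$ of $z_{n-1}$ with probability at least $(c_0/2)^{n-1}$. The same holds for the chain from $y'$, with every $z_j$ replaced by $\zeta'$. In the last block, the two killed laws share mass at least $c_0/2$ on $\{|x/T-\zeta'|\le a\}$. On this set $\sigma\ge\sigma(\zeta')/2$. Also $\sigma(\zeta)\le(1+CL^2)\sigma(\zeta')$. This proves (16).

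**Step 3: the masses are nearby.** Restrict the measures $\mu_S$ of $w$ and $w'$ to $\{\sigma\ge d\}$, and call the results $\omega$ and $\omega'$. This removes mass at most $Cd\sqrt S=C/L$.

Tile $\mathbb R^N$ by cubes $Q$ of side $r$. Let $Q^*$ be the concentric cube of side $3r$. For a union $E$ of cubes $Q$, let $E^*$ be the union of the corresponding $Q^*$. Choose $1_E\le\chi\le1_{E^*}$ with $\|\chi\|_j\le Cr^{-j}$. Then (13) and $\nu\le\nu'$ give

$$\omega(E)\le\omega'(E^*)+C/L+o(1),$$

with $C$ independent of $L$.

Apply this to the union $E$ of the cubes with $\omega'(Q^*)<\omega(Q)/2$. We get $\omega(E)\le C/L+o(1)$. So, for $L$ fixed large and all large $S$,

$$\sum_Q\min\big(\omega(Q),\omega'(Q^*)\big)\ge|\nu|/4 .$$

For each $Q$, divide (16) by $\max(\sigma(\zeta),\sigma(\zeta'))$. Average over $y$ and $y'$, using the normalized weighted masses of $w_S$ on $Q\cap\{\sigma\ge d\}$ and of $w'_S$ on $Q^*\cap\{\sigma\ge d\}$. The minimum is superadditive, and each point lies in $3^N$ of the cubes $Q^*$. Hence the integral in (15) is at least $3^{-N}c_L|\nu|/4$. This contradicts (15). ∎

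## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Clearly $u\le u'$ implies $\mu\le\mu'$. It remains to prove the converse. That gives injectivity, and Proposition 10 then gives everything else, including continuity of the inverse.

Under (B1), the mean value theorem and cooperativity give (14). So Proposition 11 applies.

Under (B2) we use the sliding method. Here $R>0\ge F_u(x,1)$. So there is $\delta>0$ with $F_u\le R$ on $[0,\delta]\cup[1-\delta,1]$. By self-adjointness $k$ is even, so $k\ge k(0)>0$. For $\tau\geq0$, the solution $u^\tau=u'(\cdot+\tau,\cdot)$ therefore has trace at least $e^{k(0)\tau}\mu$.

Call $\tau$ *good* if $u\le u^\tau$. If $\tau$ is not good, there is a point where

$$u>u^\tau,\qquad u\ge\delta,\qquad u^\tau\le1-\delta. \tag{17}$$

Otherwise (14) would hold for $u$ and $u^\tau$. By Proposition 10(d), (17) is impossible for large $\tau$. Let $\tau_*\ge0$ be least such that every $\tau\ge\tau_*$ is good.

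Suppose $\tau_*>0$. Take bad values $\tau_n\to\tau_*$, and move the points (17) into the unit cell by lattice translations. Along a subsequence, the translates of $u$ and $u^{\tau_*}$ converge to solutions $v\le v'$. These touch at a value in $[\delta,1-\delta]$. By the strong maximum principle, $v=v'\in\mathcal E\setminus\{0\}$.

By Proposition 10(a),(c), the trace $\nu$ of $v$ satisfies $\nu\ge e^{k(0)\tau_*}\nu$. So $\nu=0$, contradicting Lemma 9. Hence $\tau_*=0$ and $u\le u'$. ∎

*Proof of Corollary 2.* (a) For distinct $\lambda_j\ne0$, Theorem 1(2) shows that $u_{\sum a_j\delta_{\lambda_j}}$ is the least entire solution above the fronts $u_{a_j\delta_{\lambda_j}}$. These measures are dense. The solution $\mathbf 1$ is obtained by letting the mass tend to infinity.

(b) If $u_\mu$ is a transition front, then $V_\mu(0,x)\to0$ uniformly as $x\cdot e\to\infty$. Hence every $\lambda\in\operatorname{supp}\mu$ satisfies $\lambda\cdot x\le0$ whenever $x\cdot e>0$. So $\lambda=-se$ with $s\ge0$. Also $\mu\neq0$ and $\mu(\{0\})=0$.

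For any such $\mu$, define $X(t)$ by requiring that $\vartheta_t(ds)=e^{s(c(s)t-X(t))}\mu(ds)$ be a probability measure. Then

$$V_\mu(t,x)=\int e^{-s(x\cdot e-X(t))}\vartheta_t(ds).$$

Suppose $s_1=0$. Since $c(0+)=\infty$, we get $X(t)/t\to\infty$ and $\vartheta_t\to\delta_0$ as $t\to+\infty$. The region $\{1/2\le V_\mu\le2\}$ then has unbounded width. By Theorem 1(4), $u_\mu$ is not a transition front.

Suppose $s_1>0$. By Theorem 1(4), $u_\mu$ is a transition front, and any admissible position differs from $X$ by $O(1)$. The function $c$ is strictly decreasing on $[s_1,s_2]$. So Laplace's method gives $X(t)/t\to c(s_1)$ and $\vartheta_t\to\delta_{s_1}$ as $t\to+\infty$. Theorem 1(1),(3),(4), applied to lattice translates, then gives

$$\sup_x\big|u_\mu(t,x)-\Phi_{-s_1e}\big(s_1(X(t)-x\cdot e),t,x\big)\big|\to0 .$$

The case $t\to-\infty$ is the same, with $s_2$ in place of $s_1$. ∎

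## 7. Proof of Theorem 3

Take lattice points $(S,z)$ with $S\to\infty$. Write $H=H(S,z)$ and $\tilde u=u(\cdot+S,\cdot+z)$. We identify the limits of $\tilde u$.

**Step 1: away from the front.** If $H\le0$, a supporting hyperplane of $W$ gives $\lambda\in\partial K$ with $k(\lambda)S+\lambda\cdot z\le0$. Then $\tilde u\to0$ by (3).

If $H/\log S\to\infty$, then (4) shows that the data $\tilde u_S$ have $I(S)\to\infty$. Scale them down so that $I(S)=A$. Then $b\le CA\log S/H\to0$. By Proposition 10(b) and comparison, every limit of $\tilde u$ lies above some $u_\nu$ with $|\nu|=A$. Since $A$ is arbitrary, $\tilde u\to\mathbf 1$.

**Step 2: the differentiated adjoint mode.** Put $E_\lambda^*(s,y)=e^{-k(\lambda)s-\lambda\cdot y}\psi_\lambda(s,y)$. For $\lambda\in\partial K$, set $\xi=-k(\lambda)s-\lambda\cdot y$. Since $\lambda\cdot\nabla k=k$ on $\partial K$,

$$Z^*_\lambda:=\partial_rE^*_{r\lambda}\big|_{r=1}=(\xi+O(1))E_\lambda^*,\qquad E^*_\lambda\asymp e^\xi .$$

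The linear evolution conserves the pairings with $E^*_\lambda$ and $Z^*_\lambda$. At integer times $s$, define

$$\mathsf M(s)=\int E^*_\lambda u\,dy,\qquad\mathsf D(s)=\int Z^*_\lambda u\,dy,\qquad\mathsf D_+(s)=\int\xi_+E^*_\lambda u\,dy .$$

All estimates below are uniform in $\lambda\in\partial K$.

By (3), $u\le C\min(1,e^{-\xi})$. Also by (3), the region $|y|>\rho's$ contributes $O(e^{-s})$ to these integrals when $\rho'$ is large. By (7), the loss $g=Uu(s-1)-u(s)$ satisfies $0\le g\le C\min(1,e^{-(1+\alpha)\xi})$. Moreover,

$$\mathsf M(s-1)-\mathsf M(s)=\int E^*_\lambda g,\qquad \mathsf D(s-1)-\mathsf D(s)=\int Z^*_\lambda g .$$

Fix $q>0$ and split the integrals at $|\xi|=C_q\log s$. For $s\le s'\le2s$ this gives

$$|\mathsf D(s')-\mathsf D(s)|+|\mathsf D_+(s)-\mathsf D(s)|\le C_q\big(\mathsf M(s)\log s+s^{-q}\big). \tag{18}$$

By (3), the probability density $E_\lambda^*(2s,x)\Gamma(2s,x;s,y)/E_\lambda^*(s,y)$ gives mass at most $C\eta$ to the slab $|\xi(2s,x)|\le\eta\sqrt s$. As in the proof of (11), for $s\geq s(\eta,q)$,

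$$\mathsf M(2s)\le\frac{\mathsf D_+(2s)}{\eta\sqrt s}+C\eta\,\mathsf M(s)+C_qs^{-q}. \tag{19}$$

Put $a_j=2^{j/2}\mathsf M(2^j)$, take $q=1$, and fix $\eta$ small. Then (18) and (19) give, for $j\ge j_0$,

$$a_{j+1}\le C_{j_0}+\tfrac14a_j+C\sum_{i=j_0}^ji2^{-i/2}a_i .$$

Taking $j_0$ large shows that $(a_j)$ is bounded. So $\mathsf M(s)=O(s^{-1/2})$. By (18), $\mathsf D$ and $\mathsf D_+$ converge uniformly to a continuous function $\mathsf d(\lambda)\ge0$.

**Step 3: $\mathsf d(\lambda)>0$.** Suppose $\mathsf d(\lambda)=0$. If $\mathsf M=O(s^{-\gamma})$ with $\gamma\ge1/2$, then summing (18) gives $\mathsf D_+=O(s^{-\gamma}\log s)$. With $\eta$ small and $q=\gamma+1$, (19) gives $\mathsf M=O(s^{-\gamma-1/3})$. So $\mathsf M$ decays faster than every power.

Choose $h=h(S)\le\log^2S$ with $h/\log S\to\infty$ and $e^{h|\lambda|^2}\mathsf M(S-1)\to0$. Take a lattice point $z=-S\nabla k(\lambda)+h\lambda+O(1)$. Then $H=h|\lambda|^2+O(1)$, so $u(S,z)\to\mathbf 1$ by Step 1. But (3) gives

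$$u(S,z)\le C\,\mathsf M(S-1)/E_\lambda^*(S,z)\le Ce^{h|\lambda|^2}\mathsf M(S-1)\to0 .$$

This is a contradiction.

**Step 4: near the front.** Suppose $0\le H\le C\log S$. Let $\lambda=\lambda(S,z)$, so that $\nabla k(\lambda)=-z/S+O(\log S/S)$. Put

$$s=\lfloor S^{1/4}\rfloor,\qquad T=S-s,\qquad B=S^{-(N+2)/2}e^H .$$

Then $\tilde u_T(y-z)=u(s,y)$. For $|y|\le\rho's$, Taylor's formula and (4) give

$$T\sigma\Big(\frac{y-z}T\Big)=H+\xi(s,y)+o(1),\qquad p_T(y-z)=(\kappa(\lambda)+o(1))\,BS\,E^*_\lambda(s,y).$$

By (3), the remaining $y$ contribute $O(BSe^{-s})$ to $M(T)$. Since $H\,\mathsf M(s)\to0$, Step 2 gives, for $\tilde u$,

$$I(T)=B\big(\kappa(\lambda)\mathsf d(\lambda)+o(1)\big),\qquad M(T)\frac{\log T}T=o(B).$$

Moreover, $\mu_T/B$ concentrates at $\lambda$.

Pass to a subsequence along which $\lambda\to\lambda_\infty$ and $B\to B_\infty\in[0,\infty]$. If $B_\infty<\infty$, Proposition 10(b) and Theorem 1 give

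$$\tilde u\to u_{a\delta_{\lambda_\infty}},\qquad a=B_\infty\,\kappa(\lambda_\infty)\,\mathsf d(\lambda_\infty).$$

If $B_\infty=\infty$, scaling down $\tilde u_T$ as in Step 1 gives $\tilde u\to\mathbf 1$.

**Conclusion.** Set $\beta=\log(\kappa\mathsf d)$. Given any sequence $(t,x)$ with $t\to\infty$, write $(t,x)=(S,z)+(t',x')$ with $(t',x')$ in the unit cell. Along a subsequence, Step 1 or Step 4 applies.

If $B\to0$, both terms in the theorem tend to $0$. If $B\to\infty$, both tend to $\mathbf 1$. Otherwise,

$$H(t,x)=H(S,z)+k(\lambda_\infty)t'+\lambda_\infty\cdot x'+o(1),$$

and both terms equal $u_{a\delta_{\lambda_\infty}}(t',x')+o(1)$. In every case their difference tends to zero. ∎
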